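\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}_{\geq 0}}
\newcommand{\on}{\{-1,1\}}
\newcommand{\nnr}{\mathsf{rank}_+}
\newcommand{\degp}{\mathsf{deg}_+}
\newcommand{\dg}{\mathsf{deg}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\SA}{\mathsf{SA}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}

\title{Expanding Rectangles into Juntas:\\ A Short Proof of Lower Bounds for LP Relaxations of CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

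\begin{document}
\maketitle

\begin{abstract}
Kothari, Meka and Raghavendra proved a theorem that lifts lower bounds on non-negative degree to lower bounds on non-negative rank. They used it to show that, for constraint satisfaction problems, general linear programs do little better than the Sherali--Adams hierarchy. We give a short and elementary proof of their lifting theorem.

Its one ingredient is an exact expansion of every rectangle as a non-negative combination of conjunctions, with coefficients that decay geometrically in the width. The expansion follows by induction on the number of coordinates and uses only the spectral norm of the gadget. Since it applies to gadgets of constant size, it also shows that linear programs beating a random assignment for MAX-3SAT or MAX-3XOR on $N$ variables have size $2^{\Omega(N)}$.
\end{abstract}

\section{Introduction}

Linear programs (LPs) are a basic tool for approximating constraint satisfaction problems (CSPs), and their limits can be established without complexity assumptions. Kothari, Meka and Raghavendra \cite{KMR17} showed that no LP of size $2^{N^{o(1)}}$ improves on a random assignment for MAX-CUT, MAX-3SAT or MAX-3XOR on $N$ variables. Their main theorem, from which these bounds follow, bounds the non-negative rank of a pattern matrix from below. Its proof rests on a recursive decomposition of high-entropy distributions and a delicate analysis of the recursion tree.

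In this paper we prove that theorem, with explicit constants, by a half-page induction and a half-page calculation. The argument uses no entropy, no extractors and no dual functional.

\subsection{CSPs, linear programs and the Sherali--Adams hierarchy}

Fix a predicate $P:\on^k\to\{0,1\}$ with $k\geq1$. An instance $\cI$ on $n$ variables is a list of $k$-tuples of literals. We write $\cI(z)$ for the fraction of tuples that satisfy $P$ under $z\in\on^n$, and $\opt(\cI)=\max_z\cI(z)$.

We use the model of Chan, Lee, Raghavendra and Steurer \cite{CLRS13}. An \emph{LP relaxation} on $N$ variables consists of a polytope $\cP$, a point $p_x\in\cP$ for each $x\in\on^N$, and a vector $w_\cI$ for each instance, such that $\langle w_\cI,p_x\rangle=\cI(x)$. Its \emph{size} is the number of inequalities describing $\cP$, and its value on $\cI$ is $\max_{p\in\cP}\langle w_\cI,p\rangle$. For $c,s\leq1$, a relaxation achieves a \emph{$(c,s)$-approximation} if its value is at most $c$ whenever $\opt(\cI)\leq s$. The Sherali--Adams relaxations are recalled in Section~\ref{sec:sa}.

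\begin{theorem}\label{thm:csp}
Let $d\geq k$, and suppose that the degree-$d$ Sherali--Adams relaxation does not achieve a $(c,s)$-approximation on $n$ variables. Let $0<\eta\leq1$ and let $q$ be a positive integer. If an LP relaxation of size $R$ achieves a $(c-\eta,s)$-approximation on $N\geq qn$ variables, then
\[
R+1\;\geq\;\eta^2\left(\frac{q\,(d+1)^2}{120\,n^2}\right)^{d+1}.
\]
In particular, no LP relaxation of size at most $n^d$ achieves a $(c-n^{-d},s)$-approximation on $n^{11}$ variables.
\end{theorem}

The last sentence corresponds to \cite[Theorem~1.2]{KMR17}, with their constants taken to be $h=1$ and $H=11$. That theorem is printed with no loss in $c$, but its proof \cite[Section~7]{KMR17} concludes with $(c-1/n,s)$. We recover that conclusion and reduce the loss to $n^{-d}$. We do not claim a version with no loss at all.

Known Sherali--Adams gaps now give the following. For MAX-3SAT and MAX-3XOR, the bound in \cite[Corollary~1.3]{KMR17} was $2^{N^{\Omega(1)}}$.

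\begin{corollary}\label{cor:csp}
Fix $\epsilon>0$. On $N$ variables, an LP relaxation with integrality gap at most $8/7-\epsilon$ for MAX-3SAT, or at most $2-\epsilon$ for MAX-3XOR, has size $2^{\Omega_\epsilon(N)}$. An LP relaxation with integrality gap at most $2-\epsilon$ for MAX-CUT has size $2^{N^{\Omega_\epsilon(1)}}$.
\end{corollary}

\subsection{From degree lower bounds to rank lower bounds}

These bounds come from a statement about matrices, which requires three definitions.

\begin{definition}[Non-negative rank]
For a non-negative matrix $M$, $\nnr(M)$ is the least $r$ such that $M(x,y)=\sum_{j=1}^r u_j(x)v_j(y)$ for some non-negative functions $u_j,v_j$.
\end{definition}

\begin{definition}[Pattern matrix]
Let $A,B$ be finite sets and let $g:A\times B\to\on$ be a function, called the \emph{gadget}. For $f:\on^n\to\R$, the matrix $M_f^g$ has entries
\[
M_f^g(x,y)=f\big(g(x_1,y_1),\dots,g(x_n,y_n)\big),\qquad x\in A^n,\ y\in B^n.
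\]
We write $M_f^b$ for the case treated in \cite{KMR17}, where $A=B=\{0,1\}^b$ and
\[
g(\alpha,\beta)=(-1)^{\alpha_1+\beta_1+\sum_{i=1}^b\alpha_i\beta_i}.
\]
\end{definition}

\begin{definition}[Non-negative degree]
A \emph{conical $d$-junta} is a sum of non-negative functions on $\on^n$, each of which depends on at most $d$ coordinates. For $f\geq0$, $\degp(f)$ is the least $d\geq0$ for which $f$ is a conical $d$-junta.\footnote{The definition in \cite{KMR17} requires $d\geq1$. This matters only for constant functions, for which Theorem~\ref{thm:kmr} needs the value $0$.} The degree of $f$ as a multilinear polynomial is $\dg(f)$.
\end{definition}

Here is the main theorem of Kothari, Meka and Raghavendra, with $1/2$ and $12$ in place of their unspecified constants.

\begin{theorem}[{\cite[Theorem~1.7]{KMR17}}]\label{thm:kmr}
Let $f:\on^n\to\Rp$ satisfy $\E f=1$. For all $\eta\geq1/n$ and all $b\geq12\log n$,
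\[
\nnr(M_f^b)\;\geq\;2^{\frac b2\,(\degp(f+\eta)-8\,\dg(f))}.
\]
\end{theorem}

Our proof needs very little from the gadget, so we carry it out in general. Expectations are always uniform, and $\|w\|=(\E w^2)^{1/2}$.

\begin{definition}[$\lambda$-gadget]
For $\lambda>0$, call $g:A\times B\to\on$ a \emph{$\lambda$-gadget} if $\E g=0$ and every $w:A\to\R$ satisfies
\begin{equation}\label{eq:gadget}
\E_{\beta\in B}\Big(\E_{\alpha\in A}g(\alpha,\beta)\,w(\alpha)\Big)^2\;\leq\;\lambda^2\|w\|^2 .
\end{equation}
\end{definition}

Condition \eqref{eq:gadget} says that the matrix $g$ has spectral norm at most $\lambda\sqrt{|A||B|}$.

\begin{theorem}[Lifting]\label{thm:lift}
Let $g$ be a $\lambda$-gadget, $f:\on^n\to\Rp$ and $\eta>0$. If $D$ is an integer with $\dg(f)<D\leq\degp(f+\eta)$ and $D\geq4\lambda n$, then
\[
\nnr(M_f^g)\;\geq\;\frac{\eta^2}{\|f\|^2}\left(\frac{D}{4e\lambda n}\right)^{2D}.
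\]
\end{theorem}

When $D=\Omega(n)$, a small constant $\lambda$ already gives an exponential bound. This is the source of the improvement in Corollary~\ref{cor:csp}.

\subsection{Previous work}

The link between LP size and non-negative rank is due to Yannakakis \cite{Yan91}, and was extended to approximation in \cite{BFPS15}. Chan et al.\ \cite{CLRS13} first compared arbitrary LPs with Sherali--Adams, and obtained quasi-polynomial bounds. G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ16} introduced the approximation of rectangles by conical juntas, by means of blockwise-dense distributions.

The proof in \cite{KMR17} sharpens that method. It discards rectangles of low entropy and partitions the others into aligned blockwise-dense pieces, up to an exponentially small remainder. An extractor bound shows that each piece is a conjunction up to a multiplicative error, and a separating functional then removes the errors. We know of no other proof of Theorem~\ref{thm:kmr}. We keep their outer plan: treat each rank-one term separately, pay for the error with the shift $\eta$, and plant a hard instance to pass to CSPs. Theorem~\ref{thm:junta} below replaces the steps in between.

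Three recent papers are close to this one.
\begin{itemize}
\item The nearest in method is OpenAI's exponential bound on the positive semidefinite rank of matching \cite{Ope26}. It also processes coordinates one at a time under a variance hypothesis like \eqref{eq:gadget}, and splits into branches at each step. It does so for sums of matrix squares, using spectral projections and a fourth-order potential. Theorem~\ref{thm:junta} can be viewed as a scalar counterpart of its Fourier smoothing theorem, with conjunctions in place of squares.
\item Kothari and Lin \cite{KL26} prove a bound of $\exp(\Omega(N/\log^2N))$ for semidefinite relaxations of MAX-3XOR and related problems. Both they and \cite{Ope26} start from a sum-of-squares lower bound. This is a stronger hypothesis than that of Theorem~\ref{thm:kmr}, and it fails for the gap between $1/2$ and $1$ in MAX-CUT.
\item Part \cite{Par26} writes each biased bit of a product distribution as a mixture of a fixed bit and a uniform bit, which is the identity \eqref{eq:split} below. He also lifts Sherali--Adams degree with a constant-size index gadget. These two arguments bound non-negative \emph{tensor} rank, where each term is a product over all the variables, and do not bound the rank of a matrix.
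\end{itemize}

\section{Proof overview}

\subsection{Expanding rectangles into conjunctions}

Fix a $\lambda$-gadget $g$. A \emph{rectangle} is a pair of functions $u:A^n\to\Rp$ and $v:B^n\to\Rp$. As in \cite{GLMWZ16,KMR17}, we study the function
\[
\Acc_{u,v}(z)=\E_{x,y}\Big[u(x)\,v(y)\prod_{i=1}^n\big(1+z_i\,g(x_i,y_i)\big)\Big],\qquad z\in\on^n .
\]
The product is $2^n$ if $g(x_i,y_i)=z_i$ for all $i$, and is $0$ otherwise. Since $\E g=0$, the first case has probability $2^{-n}$. So $\Acc_{u,v}(z)$ is the average of $u(x)v(y)$ over the pairs $(x,y)$ that encode $z$.

For $\rho\in\{-1,0,1\}^n$, let $|\rho|$ be the number of non-zero entries, and let
\[
C_\rho(z)=\prod_{i=1}^n(1+\rho_iz_i).
\]
This is a positive multiple of a conjunction of $|\rho|$ literals.

\begin{theorem}[Junta expansion]\label{thm:junta}
For every $n\geq0$ and every rectangle $(u,v)$, there are numbers $a_\rho$ such that
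\[
\Acc_{u,v}=\sum_{\rho\in\{-1,0,1\}^n}a_\rho C_\rho
\qquad\text{and}\qquad
0\leq a_\rho\leq\lambda^{|\rho|}\,\|u\|\,\|v\| .
\]
\end{theorem}

The theorem comes from the identity
\begin{equation}\label{eq:split}
m+th=(m-|h|)+(1+t)\max(h,0)+(1-t)\max(-h,0),
\end{equation}
whose three coefficients are non-negative when $|h|\leq m$. We take $t=z_n$ and apply the identity pointwise to $u$, after fixing $y_n$ and averaging over $x_n$. The three coefficients are then functions of $x_1,\dots,x_{n-1}$, so each gives a rectangle on $n-1$ coordinates. The two terms that depend on $z_n$ are built from $h$, and \eqref{eq:gadget} makes their norm smaller by a factor $\lambda$.

If $\nnr(M_f^g)$ is small, summing these expansions writes $f$ as a conical junta of low degree plus a tiny tail. The tail also has low degree, because $f$ does. Adding a tiny constant therefore turns it into a conical junta of low degree as well.

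\subsection{Organization}

We work from the top down. After the preliminaries, Section~\ref{sec:lift} derives Theorems~\ref{thm:lift} and~\ref{thm:kmr} from Theorem~\ref{thm:junta}, and Section~\ref{sec:junta} proves Theorem~\ref{thm:junta}. Section~\ref{sec:csp} gives the applications to CSPs.

\section{Preliminaries}

\subsection{Basic notation and gadgets}

Logarithms are to base $2$. We write $f=\sum_{S\subseteq[n]}\hat f(S)\chi_S$, where $\chi_S(z)=\prod_{i\in S}z_i$, and put $\|\hat f\|_1=\sum_S|\hat f(S)|$. Expanding the product shows that $\|\widehat{C_\rho}\|_1=2^{|\rho|}$. Note also that $\degp(f)\leq n$ for every $f\geq0$.

\begin{fact}\label{fact:bessel}
If the columns $g(\cdot,\beta)$ of $g:A\times B\to\on$ have mean zero and are pairwise orthogonal, then $g$ is a $|B|^{-1/2}$-gadget.
\end{fact}

\begin{proof}
The columns are orthonormal, so \eqref{eq:gadget} is Bessel's inequality divided by $|B|$.
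\end{proof}

\subsection{Sherali--Adams relaxations}\label{sec:sa}

A \emph{degree-$d$ pseudoexpectation} is a linear functional $\pE$ on the functions $\on^n\to\R$ of degree at most $d$, such that $\pE[1]=1$ and $\pE$ is non-negative on conical $d$-juntas. For $d\geq k$, the degree-$d$ (or $d$-round) Sherali--Adams relaxation has value $\SA_d(\cI)=\max_{\pE}\pE[\cI]$. Directly from the definition, if $\SA_d(\cI)>c$ then $c-\cI$ is not a conical $d$-junta.

\section{Juntas and the non-negative rank of pattern matrices}\label{sec:lift}

In this section we assume Theorem~\ref{thm:junta}.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $r=\nnr(M_f^g)$ and write $M_f^g(x,y)=\sum_{j=1}^ru_j(x)v_j(y)$ with $u_j,v_j\geq0$. Averaging over the pairs that encode $z$ gives $f=\sum_j\Acc_{u_j,v_j}$. The terms are non-negative, and a uniform pair encodes a uniform $z$, so
\[
\sum_j\|u_j\|^2\|v_j\|^2=\E_{x,y}\sum_j\big(u_j(x)v_j(y)\big)^2\leq\E_{x,y}M_f^g(x,y)^2=\|f\|^2 .
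\]
By Cauchy--Schwarz, $\sum_j\|u_j\|\|v_j\|\leq\sqrt r\,\|f\|$. Summing the expansions from Theorem~\ref{thm:junta} therefore gives
\[
f=\sum_\rho a_\rho C_\rho,\qquad 0\leq a_\rho\leq\sqrt r\,\|f\|\,\lambda^{|\rho|}.
\]

Let $J$ be the sum of the terms with $|\rho|<D$, and let $T$ be the sum of the others. Then $J$ is a conical $(D-1)$-junta, and $T=f-J$ has degree less than $D$. Hence
\[
f+\|\hat T\|_1=J+\sum_{|S|<D}\big(|\hat T(S)|+\hat T(S)\chi_S\big)
\]
is a conical $(D-1)$-junta. By hypothesis $f+\eta$ is not one, so $\eta<\|\hat T\|_1$.

There are $\binom n\ell2^\ell$ vectors $\rho$ with $|\rho|=\ell$, and each has $\|\widehat{C_\rho}\|_1=2^\ell$. Using $4\lambda n/D\leq1$ and $(1+D/n)^n\leq e^D$, we get
\[
\frac{\eta}{\sqrt r\,\|f\|}
<\sum_{\ell\geq D}\binom n\ell(4\lambda)^\ell
\leq\Big(\frac{4\lambda n}{D}\Big)^{D}\sum_{\ell\geq D}\binom n\ell\Big(\frac Dn\Big)^{\ell}
\leq\Big(\frac{4e\lambda n}{D}\Big)^{D}.
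\]
Solving for $r$ finishes the proof.
\end{proof}

It remains to substitute the parameters of \cite{KMR17}.

\begin{proof}[Proof of Theorem~\ref{thm:kmr}]
Let $D=\degp(f+\eta)$ and $t=\dg(f)$. If $D\leq8t$, the claimed bound is at most $1$ and holds trivially. Otherwise $f$ is not constant, so $t\geq1$ and $n\geq D\geq9$.

Restrict the gadget to the $2^{b-1}$ columns with $\beta_1=0$. These are the functions $\alpha\mapsto(-1)^{\alpha_1+\sum_{i\geq2}\alpha_i\beta_i}$, which are distinct non-trivial characters. By Fact~\ref{fact:bessel} they form a $\lambda$-gadget $g$ with $\lambda=2^{-(b-1)/2}$, and $M_f^g$ is a submatrix of $M_f^b$.

Since $f\geq0$, we have $|\hat f(S)|\leq\E f=1$ for all $S$. Parseval's identity gives $\|f\|^2\leq(n+1)^t\leq n^{2t}$, so $\eta/\|f\|\geq n^{-t-1}\geq n^{-D}$. Also $4\sqrt2\,e<16\leq Dn$, so
\[
\frac{D}{4e\lambda n}=\frac{2^{b/2}D}{4\sqrt2\,e\,n}\geq\frac{2^{b/2}}{n^2}\geq1 .
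\]
In particular $D\geq4\lambda n$. Theorem~\ref{thm:lift} and $2^b\geq n^{12}$ now give
\[
\nnr(M_f^b)\geq n^{-2D}\Big(\frac{2^{b/2}}{n^2}\Big)^{2D}=\Big(\frac{2^b}{n^6}\Big)^{D}\geq2^{bD/2}. \qedhere
\]
\end{proof}

\section{The junta expansion theorem}\label{sec:junta}

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
We use induction on $n$. For $n=0$, $u$ and $v$ are non-negative numbers, and the only coefficient is $uv$.

For $n\geq1$, write $x=(x',\alpha)$, $y=(y',\beta)$ and $z=(z',z_n)$. For each $\beta\in B$, define
\[
m(x')=\E_\alpha u(x',\alpha),\qquad
h_\beta(x')=\E_\alpha g(\alpha,\beta)\,u(x',\alpha),\qquad
v_\beta(y')=v(y',\beta).
\]
Since $u\geq0$ and $|g|=1$, we have $|h_\beta|\leq m$. So the following functions on $A^{n-1}$ are non-negative:
\[
u_{\beta,0}=m-|h_\beta|,\qquad u_{\beta,1}=\max(h_\beta,0),\qquad u_{\beta,-1}=\max(-h_\beta,0).
\]
By \eqref{eq:split},
\[
\E_\alpha\big[u(x',\alpha)(1+z_n\,g(\alpha,\beta))\big]
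=m(x')+z_nh_\beta(x')
=\sum_{\sigma\in\{-1,0,1\}}(1+\sigma z_n)\,u_{\beta,\sigma}(x').
\]
Multiply by $v_\beta(y')\prod_{i<n}(1+z_i\,g(x_i,y_i))$ and average over $x'$, $y'$ and $\beta$. This gives
\begin{equation}\label{eq:rec}
\Acc_{u,v}(z)=\sum_{\sigma\in\{-1,0,1\}}(1+\sigma z_n)\,\E_\beta\Acc_{u_{\beta,\sigma},v_\beta}(z').
\end{equation}

The new rectangles satisfy
\begin{equation}\label{eq:norms}
\E_\beta\|v_\beta\|^2=\|v\|^2
\qquad\text{and}\qquad
\E_\beta\|u_{\beta,\sigma}\|^2\leq\lambda^{2|\sigma|}\|u\|^2 .
\end{equation}
The equality is immediate. For $\sigma=0$, the inequality holds because $0\leq u_{\beta,0}\leq m$ and $\|m\|\leq\|u\|$. For $\sigma=\pm1$ we have $0\leq u_{\beta,\sigma}\leq|h_\beta|$. Applying \eqref{eq:gadget} to $w=u(x',\cdot)$ and averaging over $x'$ gives $\E_\beta\|h_\beta\|^2\leq\lambda^2\|u\|^2$.

Now expand each $\Acc_{u_{\beta,\sigma},v_\beta}$ in \eqref{eq:rec} by the induction hypothesis. Since $(1+\sigma z_n)C_{\rho'}(z')=C_\rho(z)$ for $\rho=(\rho',\sigma)$, we obtain $\Acc_{u,v}=\sum_\rho a_\rho C_\rho$ with
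\[
0\leq a_{\rho}\leq\lambda^{|\rho'|}\,\E_\beta\big[\|u_{\beta,\sigma}\|\,\|v_\beta\|\big]\leq\lambda^{|\rho'|+|\sigma|}\,\|u\|\,\|v\| .
\]
The last step uses Cauchy--Schwarz and \eqref{eq:norms}.
\end{proof}

\section{LP lower bounds for CSPs}\label{sec:csp}

The reduction to pattern matrices is the standard one \cite{Yan91,CLRS13,KMR17}. We include it for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Choose an instance $\cI$ on $n$ variables with $\opt(\cI)\leq s$ and $\SA_d(\cI)>c$, and let $f=c-\eta-\cI$. Let $g$ be the index gadget, with $A=\on^q$, $B=[q]$ and $g(\alpha,\beta)=\alpha_\beta$. By Fact~\ref{fact:bessel}, it is a $q^{-1/2}$-gadget.

Label $qn$ of the $N$ variables by pairs in $[n]\times[q]$. View $x\in A^n$ as an assignment to them, with any remaining variables set to $1$. For $y\in B^n$, let $\cI_y$ be the instance $\cI$ with its $i$th variable renamed $(i,y_i)$. Then $\opt(\cI_y)\leq s$ and $M_f^g(x,y)=c-\eta-\cI_y(x)$.

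Let $L_1\geq0,\dots,L_R\geq0$ be the affine inequalities describing $\cP$. By the approximation guarantee, the affine function $p\mapsto c-\eta-\langle w_{\cI_y},p\rangle$ is non-negative on $\cP$. By Farkas' lemma, it agrees on $\cP$ with $\mu_0(y)+\sum_j\mu_j(y)L_j$ for some $\mu_0(y),\dots,\mu_R(y)\geq0$. Evaluating at $p_x$ gives
\[
M_f^g(x,y)=\mu_0(y)+\sum_{j=1}^RL_j(p_x)\,\mu_j(y).
\]
Hence $f\geq0$ and $\nnr(M_f^g)\leq R+1$. Since $f\leq1$, we also have $\|f\|\leq1$.

Put $D=d+1$. Then $\dg(f)\leq k<D$, and $D\leq\degp(f+\eta)$ because $c-\cI$ is not a conical $d$-junta. If $D\geq4n/\sqrt q$, the claimed bound follows from Theorem~\ref{thm:lift} and $16e^2<120$. If $D<4n/\sqrt q$, the claimed bound is less than $1$ and holds trivially.

For the last assertion, take $q=n^{10}$ and $\eta=n^{-d}$. We have $n\geq D\geq2$, so $D^2/120\geq1/30\geq n^{-5}$. Thus $R+1\geq n^{-2d}\,n^{3(d+1)}=n^{d+3}$, which forces $R>n^d$.
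\end{proof}

For the corollary we use the following known gaps, which are also the ones used in \cite[Section~7]{KMR17}.

\begin{fact}[\cite{Gri01,Sch08,CMM09}]\label{fact:gaps}
For every $\xi\in(0,1)$ there is a $\delta>0$ such that, for all large $n$, there are instances $\cI$ on $n$ variables with $\opt(\cI)\leq\tau+\xi$ and $\SA_d(\cI)>1-\xi$ in each of these cases:
\begin{enumerate}
\item MAX-3SAT with $\tau=7/8$, and MAX-3XOR with $\tau=1/2$, where $d=\lfloor\delta n\rfloor$;
\item MAX-CUT with $\tau=1/2$, where $d=\lfloor n^\delta\rfloor$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:csp}]
Choose $\xi\in(0,1/8)$ so small that $(1-2\xi)/(\tau+\xi)\geq1/\tau-\epsilon$. A relaxation with integrality gap at most $1/\tau-\epsilon$ then achieves a $(1-2\xi,\tau+\xi)$-approximation. Apply Theorem~\ref{thm:csp} with $c=1-\xi$, $s=\tau+\xi$, $\eta=\xi$ and $d$ as in Fact~\ref{fact:gaps}.

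For MAX-3SAT and MAX-3XOR, take $q=\lceil240/\delta^2\rceil$ and $n=\lfloor N/q\rfloor$. Then $R+1\geq\xi^22^{\delta n}$.

For MAX-CUT, take $n=\lfloor(N/240)^{1/3}\rfloor$ and $q=240n^2$. Each $\cI_y$ is again a MAX-CUT instance, and we get $R+1\geq\xi^22^{n^\delta}$.
\end{proof}

\end{document}
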